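\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{Invisible Complex Coefficients and the Sharp H\"older Exponent for Calder\'on's Problem in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\div\gamma\nabla u=0$, with a complex scalar coefficient $\gamma$, on a bounded Lipschitz domain in $\R^2$. We ask whether the Dirichlet and Neumann boundary values of its solutions determine~$\gamma$.

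We give an explicit nonconstant coefficient whose Dirichlet-to-Neumann map is exactly that of the Laplacian. It equals $1$ outside a disc, and it can be taken arbitrarily close to $1$ in $C^\alpha$ for any $\alpha<1/2$. Every $C^2$ coefficient has invisible perturbations of the same kind. In particular, the uniqueness theorem of Astala and P\"aiv\"arinta fails for coefficients with arbitrarily small imaginary part.

We then show that the exponent $1/2$ is sharp. If $\alpha>1/2$, then complex coefficients of class $C^\alpha$ are determined by their Dirichlet-to-Neumann maps, with no smallness assumption.
\end{abstract}

\chapter{Introduction}

Let $V\subset\R^2=\C$ be a bounded Lipschitz domain. We call a measurable function $\gamma:V\to\C$ a \emph{conductivity} if, for some $c>0$,
\begin{equation}
c\le\Re\gamma\le|\gamma|\le 1/c .
\end{equation}
By the Lax--Milgram lemma, for each $f\in H^{1/2}(\partial V)$ there is exactly one $u\in H^1(V)$ with
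\[
\begin{cases}
\div\gamma\nabla u=0&\text{in }V,\\
u=f&\text{on }\partial V.
\end{cases}
\]
The \emph{Dirichlet-to-Neumann map} $\Lambda_\gamma$ sends $f$ to the conormal derivative of $u$, defined by
\[
\langle\Lambda_\gamma f,\varphi\rangle=\int_V\gamma\nabla u\cdot\nabla\varphi,\qquad \varphi\in H^1(V).
\]

Much of the boundary value theory of real elliptic equations in the plane survives the addition of a small imaginary part. Barton \cite{Bar} proved this for the $L^p$ Dirichlet, Neumann and regularity problems, for measurable coefficient matrices independent of one coordinate. (In higher dimensions, see \cite{HKMP} for the Dirichlet and regularity problems, and \cite{Mou} for the failure of the Neumann problem.)

We consider the same issue for the inverse boundary value problem, posed by Calder\'on \cite{Cal}: does $\Lambda_\gamma$ determine $\gamma$? For real coefficients this was settled in \cite{AP}, following \cite{Nac} and \cite{BU}.

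\begin{thm}[Astala and P\"aiv\"arinta]\label{thm:AP}
Let $V$ be simply connected. If $\gamma_1$, $\gamma_2$ are real conductivities and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{thm}

Complex conductivities with two derivatives were treated by Francini \cite{Fra} when the imaginary part is small, and by Bukhgeim \cite{Buk} in general. In \cite{LTV} this was lowered to one derivative.

\begin{thm}[Lakshtanov, Tejero and Vainberg]\label{thm:LTV}
If $\gamma_1$, $\gamma_2$ are Lipschitz conductivities and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{thm}

Our first theorem shows that Theorem~\ref{thm:AP} has no extension to almost-real coefficients. Boundary measurements cannot even recognize a homogeneous medium. Let $\D$ denote the open unit disc.

\begin{thm}\label{thm:invisible}
Let $0<\alpha<1/2$ and $\varepsilon>0$. There are holomorphic functions $F$, $H$ on $\D$, with no common zero except the origin, with the following property. Put
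\begin{equation}\label{eqn:formula}
\gamma=\left(\frac{|F|^2+|H|^2-2i\Im\int_0^z(FH'-HF')}{|F|^2+|H|^2+2i\Im\int_0^z(FH'-HF')}\right)^2\quad\text{for }0<|z|<1,
\end{equation}
and $\gamma=1$ elsewhere. Then $0<\|\gamma-1\|_{C^\alpha(\C)}<\varepsilon$, and
\[\Lambda_\gamma=\Lambda_1\]
on every bounded Lipschitz domain containing $\overline\D$.
\end{thm}

The functions $F$ and $H$ are the explicit power series (\ref{eqn:FH}). The same construction works over any smooth background.

\begin{thm}\label{thm:twin}
Let $\gamma_0$ be a conductivity on $V$ which is $C^2$ near a closed disc $\overline B\subset V$. Let $0<\alpha<1/2$ and $\varepsilon>0$. Then there is a conductivity $\gamma$, equal to $\gamma_0$ outside $B$, such that
\[0<\|\gamma-\gamma_0\|_{C^\alpha(\overline V)}<\varepsilon\qquad\text{and}\qquad\Lambda_\gamma=\Lambda_{\gamma_0}.\]
The difference $\gamma-\gamma_0$ has modulus of continuity $O(s^{1/2}\log(1/s))$ as $s\to0$.
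\end{thm}

We also prove a matching uniqueness theorem, which halves the smoothness required in Theorem~\ref{thm:LTV}.

\begin{thm}\label{thm:unique}
Let $\alpha>1/2$. If $\gamma_1,\gamma_2\in C^\alpha(\overline V)$ are conductivities and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{thm}

Thus $\gamma\mapsto\Lambda_\gamma$ is injective on $C^\alpha$ conductivities if $\alpha>1/2$. If $\alpha<1/2$, it is not injective in any $C^\alpha$ neighborhood of any smooth conductivity. We do not decide the endpoint $\alpha=1/2$.

The invisible conductivities of transformation optics \cite{GLU} are anisotropic and degenerate, and the transparent potentials of \cite{GN95} do not have compact support. The coefficient (\ref{eqn:formula}) is scalar, has modulus one, and differs from $1$ only in a disc. For real conductivities in three dimensions, a recent preprint \cite{OAI} gives two bounded measurable coefficients with the same Dirichlet-to-Neumann map. Another \cite{Hol} proves uniqueness in $C^\alpha$ for $\alpha$ above approximately $0.8146$, and unique continuation for $C^{1/2}$ coefficients. We use neither result.

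Theorems~\ref{thm:invisible} and~\ref{thm:twin} are proved in Chapter~\ref{chap:invisible}. Theorem~\ref{thm:unique} is proved in Chapter~\ref{chap:unique}, using the solutions built in Chapter~\ref{chap:cgo}. Here is a summary of both arguments and their sources.

\medskip\noindent\emph{Outline for Theorems~\ref{thm:invisible} and~\ref{thm:twin}.}
The classical Moutard transformation, applied twice, uses two solutions of an equation to produce a new equation together with a map from old solutions to new ones. It was applied to pairs of harmonic polynomials in \cite{TT}, and to the conductivity equation in \cite{GN19}. We apply it to the harmonic functions $F+\bar H$ and $\bar F-H$, which gives (\ref{eqn:formula}).

If $F=z^k$ and $H=0$, the new coefficient is $1$, and the solution $z^l$ is sent to $\frac{k-l}{k+l}z^l$. This map tends to the identity as $k\to\infty$. We choose $F$ and $H$ so that, as $|z|\to1$, they take turns being dominated by monomials $z^{k_n}$ with $k_n\to\infty$. The map on solutions then becomes the identity on the unit circle.

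The change from $k_n$ to $k_{n+1}$ occupies an annulus of width about $1/(k_{n+1}-k_n)$. There $\gamma$ oscillates at frequency about $k_n$, with amplitude about $(k_{n+1}-k_n)/k_n$. Summability of the widths leads to the exponent $1/2$. This summability is the gap condition of Erd\H os and Macintyre \cite{EM}. The use of two interlaced gap series goes back to Ramey and Ullrich \cite{RU}. Raising the frequency through a sequence of thin layers is familiar from the examples of Pli\'s \cite{Pli} and Meshkov \cite{Mes}.

\medskip\noindent\emph{Outline for Theorem~\ref{thm:unique}.}
As in \cite{LTV}, we use the first-order system of \cite{BU} and the quadratic phases of \cite{Buk}. Our potentials are distributions, and we construct exponentially growing solutions only for most phases. Averaging over phases was introduced in this subject by Haberman and Tataru \cite{HT}, and combined with restriction estimates in \cite{Hab}.

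The difficulty is that the difference of the two coefficients might be detectable only at the exceptional phases. We average over both the linear and the quadratic coefficient of the phase. The $L^4$ argument of Fefferman and Zygmund \cite{Fef,Zyg}, applied to the complex parabola, then rules this out (Lemmas~\ref{lem:average} and~\ref{lem:moments}). The result is an inequality between two Sobolev norms of the difference, at every small scale, which only the zero function can satisfy.

\chapter{Definitions}

We write $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$ and $\dbar=\frac12(\partial_x+i\partial_y)$. The pairing $\langle f,\varphi\rangle$ of a distribution with a function is bilinear. The \emph{Cauchy transforms} $\partial^{-1}$ and $\dbar^{-1}$ are the convolutions with $1/(\pi\bar z)$ and $1/(\pi z)$. If $w$ has compact support, then $\partial\partial^{-1}w=\partial^{-1}\partial w=w$, and likewise for $\dbar$.

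The operator $\star$ acts on one-forms by $\star dx=dy$ and $\star dy=-dx$. For holomorphic $F$,
\begin{equation}\label{eqn:star}
\star dF=-i\,dF,\qquad \star d\bar F=i\,d\bar F .
\end{equation}

We let $H^s$ be the $L^2$ Sobolev space and $C^s$ the Besov space $B^s_{\infty,\infty}$, which for $0<s<1$ is the usual H\"older space. On a disc these spaces carry the restriction norms. If no domain is shown, the norm is taken on $\C$.

For $j\in\Z^2$ let $B_j=B(j,2)$. Fix $\chi\in C_0^\infty(B(0,1))$ whose translates $\chi_j=\chi(\cdot-j)$, $j\in\Z^2$, sum to $1$. Then $\int\chi=1$. Given $1/2<\alpha<1$, we define local norms of a function $u$ and a distribution $f$ by
\[
|u|_j=\|u\|_{C^\alpha(B_j)},\qquad [f]_j=\|f\|_{C^{\alpha-1}(B_j)} .
\]

The letters $C$ and $c$ stand for positive constants. Their dependence on parameters is specified where the parameters are introduced.

\chapter{Useful theorems}

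The following facts are standard. See \cite{Tri} and \cite[Chapter~2]{BCD} for (a)--(e), and \cite[Chapter~III]{Gia} for (f).

\begin{lem}\label{lem:standard}
Let $1/2<\alpha<1$.
\begin{enumerate}
\item[(a)] $|uv|_j\le C|u|_j|v|_j$, \ $[uf]_j\le C|u|_j[f]_j$, \ and \ $[\nabla u]_j\le C|u|_j$.
\item[(b)] $\|u\|_{H^{1/2}(B_j)}\le C|u|_j$ \ and \ $\|f\|_{H^{-1/2}(B_j)}\le C[f]_j$.
\item[(c)] The Poincar\'e inequalities
\[
|u|_j\le C|\langle u,\chi_j\rangle|+C[\nabla u]_j,\qquad
\|u\|_{H^{1/2}(B_j)}\le C|\langle u,\chi_j\rangle|+C\|\nabla u\|_{H^{-1/2}(B_j)}
\]
hold.
\item[(d)] $\sum_j\|f\|_{H^{-1/2}(B_j)}^2\le C\|f\|_{H^{-1/2}}^2$.
\item[(e)] The Cauchy transforms map elements of $C^{\alpha-1}$ supported in a fixed disc continuously into $C^\alpha_{loc}$.
\item[(f)] If $\gamma$ is a $C^\alpha$ conductivity, then weak solutions of $\div\gamma\nabla u=0$ lie in $C^{1,\alpha}_{loc}$.
\end{enumerate}
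\end{lem}

A $C^\alpha$ function is a local limit of smooth functions in $C^{\alpha'}$, for $1/2<\alpha'<\alpha$. By (a), the product rule, the identity $\nabla e^g=e^g\nabla g$, and the identity $u(vf)=(uv)f$ therefore hold for $u,v,g\in C^\alpha$ and $f\in C^{\alpha-1}$.

The next lemma is the twice iterated Moutard transformation in its Pfaffian form; see \cite{AN}. We include a proof that uses only one derivative.

\begin{lem}\label{lem:moutard}
Let $u_1,\dots,u_4$ and $\Omega_{ab}=-\Omega_{ba}$, $1\le a,b\le4$, be $C^1$ functions on an open set. Assume that $\Omega_{12}$ has no zeros and that
\begin{equation}\label{eqn:Omega}
d\Omega_{ab}=\star(u_a\,du_b-u_b\,du_a).
\end{equation}
Define
\[
\hat u_a=u_a+\frac{u_1\Omega_{2a}-u_2\Omega_{1a}}{\Omega_{12}}\quad(a=3,4),\qquad
\hat\Omega=\Omega_{34}+\frac{\Omega_{14}\Omega_{23}-\Omega_{13}\Omega_{24}}{\Omega_{12}} .
\]
Then $d\hat\Omega=\star(\hat u_3\,d\hat u_4-\hat u_4\,d\hat u_3)$.
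\end{lem}

\begin{proof}
Let $\mathbf u=(u_1,\dots,u_4)$, let $\Omega$ be the matrix $(\Omega_{ab})$, and let $e_1,\dots,e_4$ be the standard basis of $\C^4$. For $a=3,4$ put
\[x_a=e_a+\frac{\Omega_{2a}e_1-\Omega_{1a}e_2}{\Omega_{12}},\qquad p_a=x_a\cdot d\mathbf u .\]
Then $\hat u_a=x_a\cdot\mathbf u$, the first two entries of $\Omega x_a$ vanish, and $\hat\Omega=x_3\cdot\Omega x_4$. The last two entries of $dx_a$ vanish, so
\begin{equation}\label{eqn:dhat}
d\hat\Omega=x_3\cdot(d\Omega)x_4=\star(\hat u_3p_4-\hat u_4p_3).
\end{equation}
For $b=1,2$, differentiating $(\Omega x_a)_b=0$ gives $(\Omega\,dx_a)_b=-\star(u_bp_a-\hat u_a\,du_b)$. Hence
\[
\Omega_{12}\,\mathbf u\cdot dx_a=u_2(\Omega\,dx_a)_1-u_1(\Omega\,dx_a)_2=-\hat u_a\,d\Omega_{12}.
\]
Thus $p_a=d\hat u_a+\hat u_a\,d\Omega_{12}/\Omega_{12}$. When this is inserted in (\ref{eqn:dhat}), the terms containing $d\Omega_{12}$ cancel.
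\end{proof}

\chapter{Invisible perturbations}\label{chap:invisible}

After a translation and a dilation, we may take $B=\D$ in Theorem~\ref{thm:twin}. The construction depends on a large integer $K$. Constants in this chapter may depend on $\gamma_0$, but not on $K$. We write $r=|z|$.

\section{Two gap series}

Define integers
\[
k_0=K,\qquad \delta_n=\lceil k_n^{1/2}\log k_n\rceil,\qquad k_{n+1}=k_n+\delta_n .
\]
For large $K$ we have $k_{n+1}\le2k_n$ and $\delta_n\le\delta_{n+1}\le2\delta_n$, and
\[
\sum_{n\ge0}\frac1{\delta_n}=\sum_{n\ge0}\frac{k_{n+1}-k_n}{\delta_n^2}\le C\int_K^\infty\frac{ds}{s\log^2s}=\frac C{\log K}.
\]
So the radii $r_n=\exp\bigl(-6\sum_{j>n}1/\delta_j\bigr)$, $n\ge0$, increase to $1$, and we may assume $r_0\ge1/2$. Put $r_{-1}=0$. Let $c_0=1$ and $c_{n+1}=c_nr_n^{-\delta_n}$, and define
\begin{equation}\label{eqn:FH}
F(z)=\sum_{n\text{ even}}c_nz^{k_n},\qquad H(z)=\sum_{n\text{ odd}}c_nz^{k_n}.
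\end{equation}
We also set
\[
N=|F|^2+|H|^2,\qquad A(z)=\int_0^z(FH'-HF'),\qquad \theta=N+A-\bar A .
\]

Let $M_j(r)=c_jr^{k_j}$, so that $M_{j+1}/M_j=(r/r_j)^{\delta_j}$. Define functions of $r\in(0,1)$ by
\[
M=M_n,\quad k=k_n,\quad\delta=\delta_n,\quad\eta=r/k_n\qquad\text{when }r_{n-1}\le r<r_n .
\]
Then $M$ is the largest of the $M_j$. Note that $\eta\le1/K$, and that $\eta\to0$ as $r\to0$ and as $r\to1$.

\begin{dfn}
For $f\in C^1(\D\setminus\{0\})$ and a positive function $w$, we write $f=\OO(w)$ if
\[|f|\le Cw\qquad\text{and}\qquad|\nabla f|\le Cw/\eta .\]
\end{dfn}

We have $\OO(w_1)\OO(w_2)=\OO(w_1w_2)$. If $f=\OO(w)$ and $|f|\ge cw$, then $1/f=\OO(1/w)$. Every function in $C^1(\overline\D)$ is $\OO(1)$. Finally, a function which is $\OO(\eta)$ becomes Lipschitz on $\C$ when it is extended by zero.

\begin{lem}\label{lem:gap}
The series (\ref{eqn:FH}) converge in $\D$, and the following hold.
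\begin{enumerate}
\item[(a)] If $r_{n-1}\le r<r_n$, then $M_j\le20^{1-|j-n|}M$ for all $j$.
\item[(b)] Let $p\in\{1,2\}$ and let $\omega(r)$ be nondecreasing. If $f\in C^1(\D)$, $f(0)=0$ and $|\nabla f|\le C\omega M^p$, then $f=\OO(\omega\eta M^p)$.
\item[(c)] $F=\OO(M)$, $H=\OO(M)$, $N\ge M^2/4$ and $A=\OO(\delta\eta M^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r_{n-1}\le r<r_n$. Then $M_{n\pm1}\le M_n$. If $j\ge n+1$, then
\[M_{j+1}/M_j\le(r_{j-1}/r_j)^{\delta_j}=e^{-6}.\]
If $j\le n-2$, then
\[M_j/M_{j+1}\le(r_j/r_{j+1})^{\delta_j}\le e^{-3}.\]
Since $e^3>20$, this proves (a) and the convergence of the series. We will combine (a) with the bounds
\[
2^{-|j-n|}k\le k_j\le2^{|j-n|}k,\qquad |k_j-k|\le2^{|j-n|}\delta .
\]

Part (b) follows by integration along a radius, because
\[
\int_0^rM^p\le\sum_j\int_0^rM_j^p\le\sum_j\frac{rM_j(r)^p}{k_j}\le C\eta M^p .
\]

For (c), we have $\sum_jM_j\le CM$ and $\sum_jk_jM_j/r\le CM/\eta$, so $F$ and $H$ are $\OO(M)$. By (a), the terms $M_j$ with $j-n$ even and nonzero add up to at most $M/2$. Hence $\max(|F|,|H|)\ge M/2$. Lastly,
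\[
|A'|\le\frac1r\sum_{j\text{ even}}\ \sum_{l\text{ odd}}|k_l-k_j|M_jM_l .
\]
If $r\ge r_0\ge1/2$, this is at most $C\delta M^2$. If $r<r_0$, then $M_l\le20^{1-l}M_1\le2r\,20^{1-l}M$ for $l\ge1$, and we get the same bound. Now apply (b) with $\omega=\delta$.
\end{proof}

Since $A-\bar A$ is purely imaginary and $\delta\eta\le1$, it follows that
\begin{equation}\label{eqn:theta}
\theta=\OO(M^2),\qquad|\theta|\ge M^2/4,\qquad 1-\frac{\bar\theta}\theta=\frac{2(A-\bar A)}\theta=\OO(\delta\eta).
\end{equation}

\section{Solutions that behave like powers}

Let $\phi=\gamma_0^{1/2}\in C^2(\overline\D)$ and $q=\Delta\phi/\phi$. Then $\div\gamma_0\nabla u=0$ in $\D$ if and only if $w=\phi u$ solves
\begin{equation}\label{eqn:schr}
\Delta w=qw .
\end{equation}

\begin{lem}\label{lem:powers}
For each positive integer $l\ge2\|q\|_{L^\infty}$ there are $C^1$ weak solutions $Z_l^\pm$ of (\ref{eqn:schr}) in $\D$ with $Z^\pm_l(0)=0$ and
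\[
|\nabla(Z_l^+-z^l)|+|\nabla(Z_l^--\bar z^l)|\le4\|q\|_{L^\infty}r^l .
\]
\end{lem}

\begin{proof}
For $g$ satisfying $|g(\zeta)|\le|\zeta|^l$, define the area integral
\[
Gg(z)=\frac1{2\pi}\int_\D\Bigl(\log|1-z/\zeta|+\Re\sum_{j=1}^l\frac{(z/\zeta)^j}j\Bigr)g(\zeta)\,d\zeta .
\]
This is the logarithmic potential of $g$ plus a harmonic polynomial. So $Gg\in C^1$, $\Delta Gg=g$ and $Gg(0)=0$. The gradient in $z$ of the kernel in parentheses has length $|z/\zeta|^l/|z-\zeta|$. Since $\int_\D|z-\zeta|^{-1}d\zeta\le2\pi$, we obtain
\[|\nabla Gg|\le r^l,\qquad |Gg|\le\frac{r^{l+1}}{l+1}.\]
The equation $Z=z^l+G(qZ)$ can therefore be solved by iteration, with $|Z|\le2r^l$. This gives $Z_l^+$. Replacing $z^l$ by $\bar z^l$ gives $Z_l^-$.
\end{proof}

Define two solutions of (\ref{eqn:schr}) by
\[
u_1=\sum_{n\text{ even}}c_nZ^+_{k_n}+\sum_{n\text{ odd}}c_nZ^-_{k_n},\qquad
u_2=\sum_{n\text{ even}}c_nZ^-_{k_n}-\sum_{n\text{ odd}}c_nZ^+_{k_n}.
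\]
We compare them with the harmonic functions $u_1^0=F+\bar H$ and $u_2^0=\bar F-H$. By Lemmas~\ref{lem:gap} and~\ref{lem:powers}, the series converge in $C^1_{loc}(\D)$, and
\begin{equation}\label{eqn:close}
|\nabla(u_b-u_b^0)|\le CM,\qquad u_b-u_b^0=\OO(\eta M)\qquad(b=1,2).
\end{equation}

\section{The new coefficient}

\begin{proof}[Proof of Theorems~\ref{thm:invisible} and~\ref{thm:twin}]
Let $u\in H^1(V)$ be any solution of $\div\gamma_0\nabla u=0$. It is $C^1$ on $\overline\D$. Put $u_3=\phi$ and $u_4=\phi u$. Constants in estimates involving the index $4$ may depend on $u$. The choice of $K$ and the coefficient $\gamma$ will not.

The functions $u_1,\dots,u_4$ all solve (\ref{eqn:schr}), so the forms on the right of (\ref{eqn:Omega}) are continuous and closed in $\D$. Let $\Omega_{ab}$ be their primitives vanishing at the origin.

\emph{The transformed solutions.} Put $P_1=i(F-\bar H)$ and $P_2=-i(\bar F+H)$. By (\ref{eqn:star}) and direct expansion,
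\begin{equation}\label{eqn:algebra}
dP_b=-\star du_b^0,\qquad u_1^0P_2-u_2^0P_1=-2iN,\qquad\star(u_1^0\,du_2^0-u_2^0\,du_1^0)=i\,d\theta .
\end{equation}
By (\ref{eqn:close}), $|\nabla(\Omega_{12}-i\theta)|\le CM^2$. For $b=1,2$ and $a=3,4$, the form
\[
d(\Omega_{ba}-u_aP_b)=u_b\star du_a-u_a\star d(u_b-u_b^0)-P_b\,du_a
\]
is bounded by $CM$. Lemma~\ref{lem:gap}(b) now gives
\begin{equation}\label{eqn:Omegas}
\Omega_{12}=i\theta+\OO(\eta M^2),\qquad \Omega_{ba}=u_aP_b+\OO(\eta M).
\end{equation}
By (\ref{eqn:theta}), $|\Omega_{12}|\ge M^2/8$ for large $K$. So Lemma~\ref{lem:moutard} applies in $\D\setminus\{0\}$. From (\ref{eqn:close})--(\ref{eqn:Omegas}),
\begin{equation}\label{eqn:hats}
\hat u_a=\Bigl(1-\frac{2N}\theta\Bigr)u_a+\OO(\eta)=-\frac{\bar\theta}\theta\,u_a+\OO(\eta),\qquad
\hat\Omega=\Omega_{34}+\OO(\eta).
\end{equation}
In the second formula we used that $\Omega_{14}\Omega_{23}$ and $\Omega_{13}\Omega_{24}$ have the same leading term $u_3u_4P_1P_2$.

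\emph{The coefficient.} Define $\gamma=\hat u_3^{\,2}$ on $\D\setminus\{0\}$, and $\gamma=\gamma_0$ elsewhere. By (\ref{eqn:theta}) and (\ref{eqn:hats}),
\begin{equation}\label{eqn:u3}
\hat u_3+\phi=\frac{2\phi(A-\bar A)}\theta+\OO(\eta)=\OO(\delta\eta).
\end{equation}
Hence $\gamma-\gamma_0=\OO(\delta\eta)$, and so
\[
|\gamma-\gamma_0|\le Crk^{-1/2}\log k,\qquad|\nabla(\gamma-\gamma_0)|\le Ck^{1/2}\log k .
\]
In particular $\gamma-\gamma_0$ is continuous, and it tends uniformly to zero as $K\to\infty$. So $\gamma$ is a conductivity and $|\hat u_3|\ge c$ for large $K$.

Let $0<s<1/10$. The set where $k\le1/s$ is a disc, possibly empty, on which $\gamma-\gamma_0$ has Lipschitz constant at most $Cs^{-1/2}\log(1/s)$. Off this disc, $|\gamma-\gamma_0|\le Cs^{1/2}\log(1/s)$. Thus $\gamma-\gamma_0$ has modulus of continuity $Cs^{1/2}\log(1/s)$, uniformly in $K$. By interpolation with the uniform norm, $\|\gamma-\gamma_0\|_{C^\alpha}\to0$ as $K\to\infty$, for each $\alpha<1/2$.

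To see that $\gamma\ne\gamma_0$, consider the circle $r=r_0$, where $M=M_0=M_1$. There the Fourier coefficient of $A-\bar A$ at frequency $k_0+k_1$ has modulus $\delta_0M^2/(k_0+k_1)$. By (\ref{eqn:u3}), at some point of this circle
\[|\hat u_3+\phi|\ge(c\delta_0-C)/K,\]
which is positive for large $K$. Since $\hat u_3-\phi$ is close to $-2\phi$, we have $\hat u_3^{\,2}\ne\phi^2$ at that point.

\emph{The boundary values.} Let $v=\hat u_4/\hat u_3$ and $e=\hat\Omega-\Omega_{34}$ on $\D\setminus\{0\}$. By (\ref{eqn:hats}), both $v-u$ and $e$ are $\OO(\eta)$. Extend them by zero. They are then Lipschitz and supported in $\overline\D$. In particular $v\in H^1(V)$, and $v$ has the same trace as $u$.

We have $d\Omega_{34}=\gamma_0\star du$, and Lemma~\ref{lem:moutard} says that $d\hat\Omega=\gamma\star dv$. Therefore
\[
\gamma\star dv=\gamma_0\star du+de\qquad\text{almost everywhere in }V .
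\]
Since $\int_Vd\varphi\wedge de=0$ for all $\varphi\in H^1(V)$, it follows that
\[
\int_V\gamma\nabla v\cdot\nabla\varphi=\int_V\gamma_0\nabla u\cdot\nabla\varphi\qquad\text{for all }\varphi\in H^1(V).
\]
So $v$ solves $\div\gamma\nabla v=0$, with the same Dirichlet and Neumann data as $u$. As $u$ was arbitrary, $\Lambda_\gamma=\Lambda_{\gamma_0}$. This proves Theorem~\ref{thm:twin}.

If $\gamma_0=1$, then $q=0$, and $u_b=u_b^0$, $\Omega_{12}=i\theta$ and $\Omega_{b3}=P_b$ exactly. So $\gamma=(\bar\theta/\theta)^2$, which is (\ref{eqn:formula}). This proves Theorem~\ref{thm:invisible}.
\end{proof}

\chapter{Exponentially growing solutions}\label{chap:cgo}

For the rest of the paper, $\gamma_1$ and $\gamma_2$ are as in Theorem~\ref{thm:unique}. We may assume that $1/2<\alpha<1$ and $\overline V\subset\D$.

\section{Reduction to a first-order system}

\begin{lem}\label{lem:boundary}
$\gamma_1=\gamma_2$ on $\partial V$.
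\end{lem}

\begin{proof}
Let $z_0\in\partial V$, and choose $p_n\notin\overline V$ with $p_n\to z_0$. Let $w_n$ be a multiple of $1/(z-p_n)$ with $\|\nabla w_n\|_{L^2(V)}=1$. Since $V$ contains a sector with vertex $z_0$, we have $\int_V|z-p_n|^{-4}\to\infty$. So $|\nabla w_n|^2$ concentrates at $z_0$.

Let $\gamma$ be $\gamma_1$ or $\gamma_2$, and let $w_n+e_n$, with $e_n\in H^1_0(V)$, solve $\div\gamma\nabla u=0$. As $w_n$ is harmonic,
\[
\int_V\gamma|\nabla e_n|^2=-\int_V(\gamma-\gamma(z_0))\nabla w_n\cdot\nabla\bar e_n .
\]
Thus $\|\nabla e_n\|_{L^2}\to0$, and $\langle\Lambda_\gamma w_n,\bar w_n\rangle\to\gamma(z_0)$.
\end{proof}

Let $g_\nu=-\frac12\log\gamma_\nu$ for $\nu=1,2$. Extend $g_1$ to a $C^\alpha$ function with compact support in $\D$ and with $\sup|\Im g_1|<\pi/4$. Put $g_2=g_1$ outside $V$. By Lemma~\ref{lem:boundary}, $g_2\in C^\alpha$. Extend $\gamma_\nu$ to $\C$ as $e^{-2g_\nu}$. Our goal is to show that
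\[h=g_1-g_2\]
vanishes. For $g\in C^\alpha$, consider the following system and its transpose, for pairs of $C^\alpha_{loc}$ functions on $\C$:
\begin{align}
\dbar\psi_1&=(\partial g)\psi_2,&\partial\psi_2&=(\dbar g)\psi_1,\label{eqn:dirac}\\
\dbar\psi_1^*&=-(\dbar g)\psi_2^*,&\partial\psi_2^*&=-(\partial g)\psi_1^*.\label{eqn:diracT}
\end{align}

\begin{lem}\label{lem:identity}
If $\psi$ solves (\ref{eqn:dirac}) with $g=g_1$, and $\psi^*$ solves (\ref{eqn:diracT}) with $g=g_2$, then
\[
\langle\dbar h,\psi_1\psi_2^*\rangle+\langle\partial h,\psi_2\psi_1^*\rangle=0 .
\]
\end{lem}

\begin{proof}
By the product rule, (\ref{eqn:dirac}) is equivalent to
\[
\dbar(e^g\psi_1)=\partial(e^g\psi_2),\qquad\dbar(e^{-g}\psi_1)+\partial(e^{-g}\psi_2)=0 .
\]
These say that $\psi=e^{-g}(\partial u,\dbar u)$ for a solution $u$ of $\div e^{-2g}\nabla u=0$.

Let $u$ correspond to the given $\psi$. Replace $u$ inside $V$ by the solution for $\gamma_2$ with the same trace. Because $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, the resulting function solves the equation for $\gamma_2$ in all of $\C$. By Lemma~\ref{lem:standard}(f), it gives a solution $\tilde\psi$ of (\ref{eqn:dirac}) with $g=g_2$, and $\tilde\psi=\psi$ outside $\overline V$. The product rule yields
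\[
\dbar\bigl((\psi_1-\tilde\psi_1)\psi_1^*\bigr)+\partial\bigl((\psi_2-\tilde\psi_2)\psi_2^*\bigr)=(\dbar h)\psi_1\psi_2^*+(\partial h)\psi_2\psi_1^* .
\]
The functions differentiated on the left have compact support. Pair both sides with the constant $1$.
\end{proof}

\section{Construction of the solutions}

Fix $R\ge1$ and let $\tau$ be large. Until the last section of Chapter~\ref{chap:unique}, constants may depend on $R$, $\alpha$, $g_1$ and $g_2$, but not on $\tau$ or on the parameters $\lambda$, $\xi$ below. Put
\[
\epsilon=\tau^{-\alpha},\qquad L=\log\tau,\qquad\kappa=\alpha-\tfrac12>0 .
\]
We dilate by $\tau$, writing $g^\tau(z)=g(z/\tau)$. Lemma~\ref{lem:identity} is invariant under this dilation. For complex numbers $|\lambda|\le1$ and $|\xi|\le R$, let
\[
\Phi(z)=\lambda z^2/\tau+\xi z,\qquad E=e^{i\Re\Phi}.
\]
Each derivative of $E$ is bounded on $B(0,3\tau)$, uniformly in $\tau$, $\lambda$ and $\xi$.

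From now on the indices $j,k$ run over $\Z^2\cap B(0,2\tau)$, and $\langle z\rangle=1+|z|$. We will often use that $\sum_j\langle z-j\rangle^{-2}\le CL$ for $|z|\le2\tau$. Let $\zeta(z)=\zeta_0(z/\tau)$, where $\zeta_0\in C_0^\infty(B(0,3/2))$ equals $1$ on $\D$. For $C^\alpha$ functions on $\bigcup_jB_j$ define
\[
\|a\|_X=\sup_j|a|_j+\Bigl(\sum_j[\nabla a]_j^2\Bigr)^{1/2}.
\]
By Lemma~\ref{lem:standard}(a), and because $[\nabla\zeta]_j\le C/\tau$,
\begin{equation}\label{eqn:Xalgebra}
\|aa'\|_X\le C\|a\|_X\|a'\|_X,\qquad\|1\|_X+\|\zeta\|_X\le C .
\end{equation}

\begin{lem}\label{lem:cauchy}
Let $T$ be either Cauchy transform, and let $f\in C^{\alpha-1}$ be supported in $B(0,3\tau/2)$. Then
\[
|Tf|_j\le C\sum_k\frac{[f]_k}{\langle j-k\rangle},\qquad
[\nabla Tf]_j\le C\sum_k\frac{[f]_k}{\langle j-k\rangle^2},\qquad
\|Tf\|_X\le CL\Bigl(\sum_k[f]_k^2\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
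Write $f=\sum_k\chi_kf$, where $\|\chi_kf\|_{C^{\alpha-1}}\le C[f]_k$. For $|j-k|\le5$, use Lemma~\ref{lem:standard}(e). For $|j-k|>5$, the kernel of $T$ is smooth on $B_j\times B_k$, and its derivatives of order $p\ge0$ are at most $C_p|j-k|^{-1-p}$. This proves the first two bounds. The third follows from them by the Cauchy--Schwarz inequality and Young's convolution inequality.
\end{proof}

Set
\begin{align*}
Q_1&=\dbar g_1^\tau,&Q_1'&=\partial g_1^\tau,&T_1&=\partial^{-1},&T_1'&=\dbar^{-1},\\
Q_2&=-\dbar g_2^\tau,&Q_2'&=-\partial g_2^\tau,&T_2&=\dbar^{-1},&T_2'&=\partial^{-1}.
\end{align*}
The four distributions are supported in $B(0,\tau)$. Since $|g_\nu^\tau-g_\nu^\tau(j)|_j\le C\epsilon$,
\begin{equation}\label{eqn:Qsize}
[EQ_\nu]_j+[\bar EQ_\nu']_j\le C\epsilon .
\end{equation}
Suppose that $a_\nu,b_\nu\in C^\alpha_{loc}$ satisfy
\begin{equation}\label{eqn:integral}
a_\nu=1+T_\nu'(\bar EQ_\nu'b_\nu),\qquad b_\nu=T_\nu(EQ_\nu a_\nu)\qquad(\nu=1,2).
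\end{equation}
Then $\psi=(e^{i\Phi/2}a_1,\,e^{-i\bar\Phi/2}b_1)$ solves (\ref{eqn:dirac}) with $g=g_1^\tau$, and $\psi^*=(e^{-i\Phi/2}b_2,\,e^{i\bar\Phi/2}a_2)$ solves (\ref{eqn:diracT}) with $g=g_2^\tau$. Writing
\[f=\dbar h^\tau,\qquad f'=\partial h^\tau,\]
we obtain from Lemma~\ref{lem:identity} that
\begin{equation}\label{eqn:main}
\langle Ef,a_1a_2\rangle+\langle\bar Ef',b_1b_2\rangle=0 .
\end{equation}

The solvability of (\ref{eqn:integral}) is governed by the following functions of $(\lambda,\xi)$:
\[
U_\nu=T_\nu(EQ_\nu),\qquad
\mu_j^2=\sum_{\nu=1}^2\sum_k\frac{|U_\nu|_k^2}{\langle j-k\rangle^2},\qquad
m^2=\sum_j\mu_j^2 .
\]

\begin{lem}\label{lem:cgo}
If $\tau$ is large and $\epsilon m\le\tau^{-\kappa}$, then (\ref{eqn:integral}) has solutions with
\[\|a_\nu-1\|_X\le CL\epsilon m\le1,\qquad|b_\nu|_j\le C\mu_j .\]
\end{lem}

\begin{proof}
Take $\nu=1$; for $\nu=2$, exchange $\partial$ and $\dbar$. Since $EQ_1=\partial U_1$ and $\zeta=1$ near the support of $Q_1$, the product rule gives
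\[
T_1(EQ_1a)=\zeta aU_1-T_1\bigl(U_1\,\partial(\zeta a)\bigr).
\]
By Lemma~\ref{lem:cauchy}, the Cauchy--Schwarz inequality and (\ref{eqn:Xalgebra}),
\begin{equation}\label{eqn:bbound}
|T_1(EQ_1a)|_j\le C|a|_j|U_1|_j+C\sum_k\frac{|U_1|_k\,[\nabla(\zeta a)]_k}{\langle j-k\rangle}\le C\mu_j\|a\|_X .
\end{equation}
By Lemma~\ref{lem:cauchy} and (\ref{eqn:Qsize}),
\[\|T_1'(\bar EQ_1'b)\|_X\le CL\epsilon\Bigl(\sum_j|b|_j^2\Bigr)^{1/2}.\]
So the map $a\mapsto T_1'(\bar EQ_1'T_1(EQ_1a))$ has norm at most $CL\epsilon m\le CL\tau^{-\kappa}$ with respect to $\|\cdot\|_X$. For large $\tau$, a Neumann series gives $a_1$, and (\ref{eqn:bbound}) bounds $b_1$. The formulas (\ref{eqn:integral}) extend both functions to $\C$.
\end{proof}

\section{Averaging over the phase}

Let $\E$ denote the average over $|\lambda|\le1$ and $|\xi|\le R$ with respect to Lebesgue measure on $\C^2$.

\begin{dfn}
Let $G\ge0$ be a function in $L^2(B(0,2\tau))$. A distribution $P$, independent of $(\lambda,\xi)$, is \emph{dominated by} $G$ if $P=P_0+\partial P_1+\dbar P_2$, where the $P_l$ are functions supported in $B(0,2\tau)$ and $|P_l|\le G$.
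\end{dfn}

\begin{lem}\label{lem:average}
If $P$ and $P'$ are dominated by $G$ and $G'$, then
\begin{align}
\E\,|\langle P,E\rangle|^2&\le C\int G^2,\label{eqn:L2}\\
\E\,|\langle P,E\rangle\langle P',E\rangle|^2&\le C\tau^2\iint\frac{G(z)^2\,G'(z')^2}{\langle z-z'\rangle^2}\,dz\,dz'.\label{eqn:L4}
\end{align}
\end{lem}

\begin{proof}
We have $\partial E=i(\lambda z/\tau+\xi/2)E$ and $\dbar E=i(\bar\lambda\bar z/\tau+\bar\xi/2)E$. So $\langle P,E\rangle$ is a linear combination, with bounded coefficients, of the integrals of $E$ against the five functions $P_0$, $P_1$, $P_2$, $zP_1/\tau$ and $\bar zP_2/\tau$. These functions do not depend on $(\lambda,\xi)$. We may therefore assume that $P$ and $P'$ are functions with $|P|\le G$ and $|P'|\le G'$.

Then (\ref{eqn:L2}) is Plancherel's theorem in $\xi$. For (\ref{eqn:L4}), let $s=z+z'$ and $t=z-z'$, so that $z^2+z'^2=(s^2+t^2)/2$. Write $Y(s,t)=P(z)P'(z')$. With all integrals taken with respect to area,
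\[
\langle P,E\rangle\langle P',E\rangle=\frac14\int e^{i\Re(\xi s+\lambda s^2/2\tau)}J(s,\lambda)\,ds,\qquad
J(s,\lambda)=\int Y(s,t)e^{i\Re(\lambda t^2/2\tau)}\,dt .
\]
By Plancherel's theorem in $\xi$, the left side of (\ref{eqn:L4}) is at most $C\int\int_{|\lambda|\le1}|J(s,\lambda)|^2\,d\lambda\,ds$.

Split the integral defining $J$ into the region $|t|\le1$ and two halves of the region $|t|>1$, on each of which $t\mapsto t^2$ is injective. On the first region use the Cauchy--Schwarz inequality. On the other two, substitute $w=t^2/2\tau$, which has Jacobian $|t|^2/\tau^2$, and use Plancherel's theorem in $\lambda$. This gives
\[
\int_{|\lambda|\le1}|J(s,\lambda)|^2\,d\lambda\le C\int_{|t|\le1}|Y(s,t)|^2\,dt+C\tau^2\int_{|t|>1}\frac{|Y(s,t)|^2}{|t|^2}\,dt .
\]
Integration in $s$ proves (\ref{eqn:L4}).
\end{proof}

We measure the difference of the coefficients by
\[
D=\|f\|_{H^{-1/2}}=\|f'\|_{H^{-1/2}},\qquad W=\partial^{-1}(Ef),\qquad n^2=\sum_j\|W\|_{H^{1/2}(B_j)}^2 .
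\]
The second estimate below says that, up to logarithms, $m$ and $n$ behave as if they were independent.

\begin{lem}\label{lem:moments}
We have $\E\,\mu_j^2\le CL^3\epsilon^2$ for every $j$, and $\E\,m^2n^2\le CL^4\epsilon^2\tau^2D^2$.
\end{lem}

\begin{proof}
Decompose $g_\nu^\tau=g_\nu^\tau*\chi+(g_\nu^\tau-g_\nu^\tau*\chi)$. The gradient of the first term and the second term itself are bounded by $C\epsilon$. So $Q_\nu$ is dominated by $C\epsilon$. In the same way, $f$ is dominated by
\[G=|f*\chi|+|h^\tau-h^\tau*\chi|,\]
and $\|G\|_{L^2}\le CD$ by Plancherel's theorem.

For either Cauchy transform $T$ we have $|T\chi_j|+|\nabla T\chi_j|\le C\langle z-j\rangle^{-1}$. By the product rule, $(T_\nu\chi_j)Q_\nu$ is dominated by $C\epsilon\langle z-j\rangle^{-1}$, and $(\partial^{-1}\chi_j)f$ is dominated by $CG\langle z-j\rangle^{-1}$. Moreover
\[
\langle U_\nu,\chi_j\rangle=-\langle(T_\nu\chi_j)Q_\nu,E\rangle,\qquad
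\langle W,\chi_j\rangle=-\langle(\partial^{-1}\chi_j)f,E\rangle .
\]
Let $S=\sum_{\nu,j}|\langle U_\nu,\chi_j\rangle|^2$ and $S'=\sum_j|\langle W,\chi_j\rangle|^2$. By (\ref{eqn:L2}),
\[
\E\,|\langle U_\nu,\chi_j\rangle|^2\le CL\epsilon^2,\qquad\E\,S\le CL\epsilon^2\tau^2,\qquad\E\,S'\le CLD^2 .
\]
By (\ref{eqn:L4}),
\[
\E\,SS'\le C\tau^2L^2\epsilon^2\iint_{|z|,|z'|\le2\tau}\frac{G(z')^2}{\langle z-z'\rangle^2}\,dz\,dz'\le CL^3\epsilon^2\tau^2D^2 .
\]

It remains to pass from local averages to local norms. By Lemma~\ref{lem:cauchy} and (\ref{eqn:Qsize}), $[\nabla U_\nu]_j\le CL\epsilon$. Since $\nabla\partial^{-1}$ is a bounded Fourier multiplier and $\zeta E$ has bounded derivatives, $\|\nabla W\|_{H^{-1/2}}\le CD$. Parts (c) and (d) of Lemma~\ref{lem:standard} now give
\[
|U_\nu|_j\le C|\langle U_\nu,\chi_j\rangle|+CL\epsilon,\qquad n^2\le C(S'+D^2).
\]
The first inequality yields $\E\,|U_\nu|_j^2\le CL^2\epsilon^2$, and hence the bound on $\E\,\mu_j^2$. It also yields $m^2\le CL(S+L^2\epsilon^2\tau^2)$. Multiplying the bounds on $m^2$ and $n^2$ and averaging finishes the proof.
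\end{proof}

\chapter{Uniqueness}\label{chap:unique}

\section{A bound on the Fourier transform of the difference}

\begin{lem}\label{lem:small}
For large $\tau$, \ $\E\,|\langle f,E\rangle|^2\le CL^4\tau^{-2\kappa}D^2$.
\end{lem}

\begin{proof}
For $w\in C^\alpha_{loc}$ we have
\[\langle Ef,w\rangle=\langle\partial W,\zeta w\rangle=-\sum_j\langle\partial(\zeta w),\chi_jW\rangle .\]
By Lemma~\ref{lem:standard}(b) and (\ref{eqn:Xalgebra}),
\begin{equation}\label{eqn:dual}
|\langle Ef,w\rangle|\le C\sum_j[\nabla(\zeta w)]_j\|W\|_{H^{1/2}(B_j)}\le Cn\|w\|_X .
\end{equation}
Let $d_j=\|f'\|_{H^{-1/2}(B_j)}$. These numbers do not depend on $(\lambda,\xi)$, and $\sum_jd_j^2\le CD^2$ by Lemma~\ref{lem:standard}(d).

Suppose first that $\epsilon m\le\tau^{-\kappa}$, and take $a_\nu$, $b_\nu$ from Lemma~\ref{lem:cgo}. By (\ref{eqn:main}),
\[
\langle f,E\rangle=-\langle Ef,a_1a_2-1\rangle-\sum_j\langle f',\chi_j\bar Eb_1b_2\rangle .
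\]
The first term is at most $CL\epsilon mn$ in modulus, by (\ref{eqn:dual}) and (\ref{eqn:Xalgebra}). By parts (a) and (b) of Lemma~\ref{lem:standard}, the second is at most
\[
C\sum_jd_j\mu_j^2\le Cm\Bigl(\sum_jd_j^2\mu_j^2\Bigr)^{1/2}\le\frac{C\tau^{-\kappa}}\epsilon\Bigl(\sum_jd_j^2\mu_j^2\Bigr)^{1/2}.
\]

Suppose instead that $\epsilon m>\tau^{-\kappa}$. Then (\ref{eqn:dual}) with $w=1$ gives
\[|\langle f,E\rangle|\le Cn\le C\tau^\kappa\epsilon mn .\]

Since $L\le C\tau^\kappa$, in both cases
\[
|\langle f,E\rangle|^2\le C\tau^{2\kappa}\epsilon^2m^2n^2+C\tau^{-2\kappa}\epsilon^{-2}\sum_jd_j^2\mu_j^2 .
\]
By Lemma~\ref{lem:moments}, the average of the right side is at most
\[C\bigl(L^4\tau^{2\kappa}\,\tau^2\epsilon^4+L^3\tau^{-2\kappa}\bigr)D^2 .\]
Finally, $\tau^2\epsilon^4=\tau^{-4\kappa}$.
\end{proof}

\section{Choice of scale}

In this section we display the dependence of constants on $R$.

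\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $e_\lambda=e^{i\Re(\lambda z^2/\tau)}$. The functions $\zeta e_\lambda$ and $\zeta\bar e_\lambda$ are bounded, with bounded gradients, uniformly in $\tau$ and $|\lambda|\le1$. Multiplication by them is therefore uniformly bounded on $H^{-1}$ and on $H^{-1/2}$. Splitting the frequencies at radius $R$, we get
\[
\|f\|_{H^{-1}}^2\le C\|e_\lambda f\|_{H^{-1}}^2\le C\int_{|\xi|\le R}|\widehat{e_\lambda f}(\xi)|^2\,d\xi+\frac CR\|f\|_{H^{-1/2}}^2,
\]
with $C$ independent of $R$. Now $\langle f,E\rangle=\widehat{e_\lambda f}(-\bar\xi)$. Averaging in $\lambda$ and applying Lemma~\ref{lem:small}, we find that for each $R$ and all large $\tau$,
\begin{equation}\label{eqn:twonorms}
\|\dbar h^\tau\|_{H^{-1}}^2\le\Bigl(C_R(\log\tau)^4\tau^{-2\kappa}+\frac CR\Bigr)\|\dbar h^\tau\|_{H^{-1/2}}^2 .
\end{equation}

Assume that $h\ne0$. Then (\ref{eqn:twonorms}) shows that
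\begin{equation}\label{eqn:ratio}
\frac{\|\dbar h^\tau\|_{H^{-1}}}{\|\dbar h^\tau\|_{H^{-1/2}}}\to0\qquad\text{as }\tau\to\infty .
\end{equation}
Let
\[I(s)=\int_{|\xi|\le s}|\xi|^2|\hat h(\xi)|^2\,d\xi,\]
and fix $\beta$ with $2-2\alpha<\beta<1$. Since $h\in H^\sigma$ for all $\sigma<\alpha$, the continuous function $s^{-\beta}I(s)$ tends to zero as $s\to\infty$. It is positive for large $s$, so it attains a maximum on each half-line $[s_0,\infty)$, $s_0>0$. Hence there are arbitrarily large $\tau$ such that
\[
I(s)\le(s/\tau)^\beta I(\tau)\qquad\text{for all }s\ge\tau .
\]
By a change of variables,
\[
\|\dbar h^\tau\|_{H^{-\sigma}}^2=c\int\bigl(1+|\xi|^2/\tau^2\bigr)^{-\sigma}|\xi|^2|\hat h(\xi)|^2\,d\xi .
\]
For the values of $\tau$ just chosen, it follows that
\[
\|\dbar h^\tau\|_{H^{-1/2}}^2\le C\sum_{p\ge0}2^{-p}I(2^p\tau)\le C\sum_{p\ge0}2^{(\beta-1)p}I(\tau)\le C\|\dbar h^\tau\|_{H^{-1}}^2 .
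\]
This contradicts (\ref{eqn:ratio}). So $h=0$, and $\gamma_1=\gamma_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} K. Astala and L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. 163 (2006).

\bibitem{AN} C. Athorne and J. J. C. Nimmo, \emph{On the Moutard transformation for integrable partial differential equations}, Inverse Problems 7 (1991).

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{Bar} A. Barton, \emph{Elliptic partial differential equations with complex coefficients}, thesis, University of Chicago, arXiv:0911.2513.

\bibitem{Hol} \emph{Boundary measurements and unique continuation for scalar H\"older conductivities}, preprint, arXiv:2612.10207.

\bibitem{BU} R. Brown and G. Uhlmann, \emph{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. Partial Differential Equations 22 (1997).

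\bibitem{Buk} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008).

\bibitem{Cal} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Rio de Janeiro, 1980.

\bibitem{EM} P. Erd\H os and A. J. Macintyre, \emph{Integral functions with gap power series}, Proc. Edinburgh Math. Soc. 10 (1954).

\bibitem{Fef} C. Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. 124 (1970).

\bibitem{Fra} E. Francini, \emph{Recovering a complex coefficient in a planar domain from the Dirichlet-to-Neumann map}, Inverse Problems 16 (2000).

\bibitem{Gia} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, \emph{On nonuniqueness for Calder\'on's inverse problem}, Math. Res. Lett. 10 (2003).

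\bibitem{GN95} P. G. Grinevich and R. G. Novikov, \emph{Transparent potentials at fixed energy in dimension two. Fixed-energy dispersion relations for the fast decaying potentials}, Comm. Math. Phys. 174 (1995).

\bibitem{GN19} P. G. Grinevich and R. G. Novikov, \emph{Moutard transforms for the conductivity equation}, Lett. Math. Phys. 109 (2019), arXiv:1801.00295.

\bibitem{Hab} B. Haberman, \emph{Uniqueness in Calder\'on's problem for conductivities with unbounded gradient}, Comm. Math. Phys. 340 (2015).

\bibitem{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013).

\bibitem{HKMP} S. Hofmann, C. Kenig, S. Mayboroda and J. Pipher, \emph{The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients}, Math. Ann. 361 (2015).

\bibitem{LTV} E. Lakshtanov, J. Tejero and B. Vainberg, \emph{Uniqueness in the inverse conductivity problem for complex-valued Lipschitz conductivities in the plane}, SIAM J. Math. Anal. 49 (2017), arXiv:1703.04905.

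\bibitem{Mes} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Mat. Sb. 182 (1991).

\bibitem{Mou} M. Mourgoglou, \emph{On the $L^p$-Neumann problem for divergence form elliptic equations in the upper half-space}, preprint, arXiv:2611.24808.

\bibitem{Nac} A. Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. 143 (1996).

\bibitem{OAI} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, September 2026, github.com/openai/math.

\bibitem{Pli} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963).

\bibitem{RU} W. Ramey and D. Ullrich, \emph{Bounded mean oscillation of Bloch pull-backs}, Math. Ann. 291 (1991).

\bibitem{TT} I. A. Taimanov and S. P. Tsarev, \emph{Two-dimensional rational solitons and their blowup via the Moutard transformation}, Theoret. and Math. Phys. 157 (2008).

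\bibitem{Tri} H. Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983, and \emph{Theory of Function Spaces II}, Birkh\"auser, 1992.

\bibitem{Zyg} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
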